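\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\HH{\mathbb{H}}
\def\eps{\varepsilon}
\def\vf{\varphi}
\def\G{\Gamma}
\def\A{\mathcal{A}}
\def\LL{\mathcal{L}}
\def\N{\mathcal{N}}
\def\St{\mathrm{St}}
\def\vol{\mathrm{vol}}
\newcommand{\stage}[1]{\par\medskip\noindent$\bullet$\ {\sl #1}\par\medskip}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}

\title{Deciding commensurability of 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an algorithm that decides whether two compact 3-manifolds with empty or toral boundary, orientable or not, have a common finite cover. The only restriction is that one of them has no prime summand built entirely from arithmetic hyperbolic pieces. For graph manifolds we obtain a complete classification: two of them are commensurable exactly when an explicit finite linear system has a positive solution. As corollaries, commensurability is decidable for the corresponding closed 3-manifold groups, and for right-angled Artin groups defined by trees.
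\end{abstract}

\maketitle

\section*{Introduction}

Geometrisation has led to solutions of the classical decision problems for 3-manifolds. The word problem in their groups is solvable \cite{epstein}. The conjugacy problem was solved by Pr\'eaux, first for orientable manifolds \cite{P06} and then for non-orientable ones \cite{P16}, by comparing the graph of groups of a manifold with that of a finite cover. Closed orientable 3-manifolds can be told apart by an algorithm \cite{SS,kuperberg}; see \cite{AFWd} for a survey. Since Thurston, however, much of the theory has been concerned with 3-manifolds \emph{up to finite covers}. This paper is about the corresponding classification problem.

Two manifolds are \emph{commensurable} if they have homeomorphic finite covers, and two groups are \emph{commensurable} if they have isomorphic subgroups of finite index. The \emph{commensurability problem} asks for an algorithm that decides this relation. When a common cover exists, a search will find it. The difficulty is to certify that none exists, since there is no evident bound on its degree.

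Unless otherwise stated, a 3-manifold is compact and connected, is given by a triangulation, and has a boundary (possibly empty) made of tori and Klein bottles. We use the geometrisation theorem freely; see \cite{AFW}. An orientable irreducible 3-manifold is \emph{geometric} if it is Seifert fibred, modelled on $Sol$, or hyperbolic of finite volume. A \emph{graph manifold} is a non-geometric one whose JSJ pieces are all Seifert fibred. A non-geometric one is \emph{totally arithmetic} if it has a finite cover whose JSJ pieces are all arithmetic hyperbolic manifolds.

Commensurability of geometric manifolds is well understood \cite{N97,MR,GHH}. Much less is known for the others. Neumann \cite{N97} found invariants of graph manifolds and studied in detail those with two pieces. Behrstock and Neumann showed that all closed graph manifold groups are quasi-isometric \cite{BN08}, so large-scale geometry cannot separate their commensurability classes. In \cite{BN12} they treated manifolds with non-arithmetic hyperbolic pieces, and showed in a special case that quasi-isometry implies commensurability. The work closest to ours is that of Casals-Ruiz, Kazachkov and Zakharov \cite{CKZ1,CKZ2} on right-angled Artin groups defined by trees, which are graph manifold groups. They showed that a commensuration yields a positive solution of a linear system, and used this necessary condition to treat trees of diameter 4 and paths. To our knowledge no algorithm was known for graph manifolds, or even for arbitrary trees.

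We solve the problem for all 3-manifolds with no totally arithmetic summand. We do not settle the totally arithmetic case.

As in proofs of Leighton's theorem on graphs \cite{leighton,woodhouse}, we assemble a common cover from local ones whose multiplicities satisfy linear gluing equations. Here there are infinitely many local covers, for two reasons: the fibre of a Seifert piece can be rescaled by any rational number, and an arithmetic piece has infinitely many essentially different commensurations. The proof rests on one observation for each. First, the equations at a Seifert piece are \emph{affine} in the scales of its neighbours, so all the scales can be replaced by just two, a very small one and a very large one. Second, a Seifert or non-arithmetic piece anywhere in the manifold bounds the commensurations of \emph{all} its hyperbolic pieces, including the arithmetic ones.

\section{Statement of the results}

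\noindent{\bf Theorem A. [Main result.]} {\it There is an algorithm which, given two 3-manifolds $M$ and $M'$ such that no prime summand of the orientation cover of $M$ is totally arithmetic, decides whether $M$ and $M'$ are commensurable. When $M$ and $M'$ are closed, one can also decide whether $\pi_1(M)$ and $\pi_1(M')$ are commensurable.}\medskip

Here an orientable manifold is regarded as its own orientation cover. For graph manifolds the answer is explicit. To state it we fix some notation, which is used throughout the paper.

An oriented non-geometric manifold $M$ is \emph{prepared} if each JSJ piece is either hyperbolic or a product $\Sigma\times S^1$, with $\Sigma$ orientable and $\chi(\Sigma)<0$. Every non-geometric manifold has a prepared finite cover \cite{hempel87,AFW}. The JSJ decomposition of a prepared manifold lifts to the JSJ decomposition of any finite cover.

The JSJ graph has a vertex $v$ for each piece $M_v$. We write $\St(v)$ for the set of oriented edges with origin $v$, and $\bar e$ for the reverse of $e$. Each $e\in\St(v)$ corresponds to a boundary torus $T_e$ of $M_v$, called \emph{inner}, which is glued to $T_{\bar e}$. The other boundary tori of $M_v$ lie in $\partial M$ and are called \emph{free}. We call $v$ a \emph{boundary vertex} if $M_v$ has a free torus, and an \emph{interior vertex} otherwise.

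For a Seifert vertex $v$, fix a product structure $M_v=\Sigma_v\times S^1$ and orient the factors compatibly with $M$. Put $a_v=-\chi(\Sigma_v)$. Then $H_1(T_e;\Z)$ has the basis $(c_e,f_v)$ given by the oriented boundary of $\Sigma_v$ and the fibre. If $e$ ends at a Seifert vertex $w$, write
$$f_w=p_e\,c_e+q_e\,f_v .$$
One has $p_e=p_{\bar e}\neq0$. If $v$ is interior and all its neighbours are Seifert, its \emph{charge} is $k_v=\sum_{e\in\St(v)}q_e/p_e$.

A prepared graph manifold is \emph{normalised} if its graph is bipartite and all $p_e$ are positive. Changing the orientations of both factors of $M_v$ changes the sign of $p_e$ on the edges joining $v$ to other vertices. So the obstructions to being normalised are two classes in the first cohomology of the graph with coefficients in $\Z/2$, and they vanish in a cover of degree at most 4. Primed letters always refer to $M'$.\medskip

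\noindent{\bf Theorem B.} {\it Two normalised graph manifolds $M$, $M'$ are commensurable if and only if, for $\eta=1$ or for $\eta=-1$, there are rational matrices $X^{e,e'}=(x^{e,e'}_{ij})_{i,j\in\{0,1\}}$, one for each pair of oriented edges, and rational vectors $(y^{v,v'}_0,y^{v,v'}_1)$, one for each pair of vertices, such that:
\begin{itemize}
\item[(B1)] $X^{\bar e,\bar e'}$ is the transpose of $X^{e,e'}$;
\item[(B2)] for all $v,v'$ and $i\in\{0,1\}$,
\begin{align*}
\sum_{e'\in\St(v')}x^{e,e'}_{i0}&=y_i^{v,v'}&&\text{for each }e\in\St(v),\\
\sum_{e\in\St(v)}\frac{p_{e'}}{p_e}\,x^{e,e'}_{i1}&=\frac{a_v}{a_{v'}}\,y_i^{v,v'}&&\text{for each }e'\in\St(v');
\end{align*}
\item[(B3)] for $e\in\St(v)$ and $e'\in\St(v')$: if exactly one of $v,v'$ is interior then $X^{e,e'}=0$, and if both are interior then
$$a_{v'}k_v\,x^{e,e'}_{1j}=\eta\,a_vk_{v'}\,x^{e,e'}_{0j}\qquad(j=0,1);$$
\item[(B4)] each $X^{e,e'}$ is zero or has four positive entries, and not all of them are zero.
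\end{itemize}
This can be decided in time polynomial in the size of the graphs and of the integers $a_v,p_e,q_e$ and their primed versions, written in binary.}\medskip

For example, suppose that each manifold is closed and consists of two pieces of non-zero charge glued along one torus. The system then says that $p_e^2k_vk_w$ and $a_v^2k_w/(a_w^2k_v)$ take the same values on $M$ and $M'$, up to exchanging $v$ and $w$; compare \cite{N97}.

A further consequence concerns the right-angled Artin group $A(\Lambda)$ of a finite tree $\Lambda$. It has one generator for each vertex, and adjacent generators commute. If $\Lambda$ has diameter at most 2 then $A(\Lambda)$ is the product of $\Z$ with a free group, so we leave this case aside. Otherwise $A(\Lambda)$ is the group of a normalised graph manifold $M(\Lambda)$ (see \cite{BN08}). Its graph is $\Lambda$ with the leaves removed. Every vertex is a boundary vertex, $a_v=\deg_\Lambda(v)-1$, and $p_e=1$.\medskip

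\noindent{\bf Theorem C.} {\it Let $\Lambda,\Lambda'$ be finite trees of diameter at least 3. Then $A(\Lambda)$ and $A(\Lambda')$ are commensurable if and only if conditions {\rm (B1), (B2), (B4)} for $M(\Lambda)$ and $M(\Lambda')$ can be satisfied. This can be decided in polynomial time.}\medskip

The ``only if'' part is, in different notation, the necessary condition of \cite{CKZ1,CKZ2}. The converse is new.\medskip

\noindent{\it Proof that Theorem B $\implies$ Theorem C.}
Condition (B3) is empty here, so a solution gives a common cover of the two manifolds.

Conversely, let a group $H$ be embedded with finite index in both groups. Its JSJ tree is determined by $H$ alone. Indeed the vertex groups are the non-abelian centralisers of non-trivial elements \cite[Theorem VI.1.6]{JS}, and two distinct ones are adjacent exactly when they intersect in $\Z^2$. So the two covers with group $H$ have the same graph of groups.

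Consider one of its vertices, lying over $v$ and $v'$. Let $d,d'$ be the degrees on the fibre and $D,D'$ the degrees on the base. Put $\rho=d'/d$ and $\nu=Dd$. The vertex group modulo its centre is free of rank $1+Da_v=1+D'a_{v'}$, so $D'd'=\nu\rho\,a_v/a_{v'}$.

Next consider an edge leaving this vertex and lying over $e$ and $e'$. Let $m,m'$ be its degrees over $T_e,T_{e'}$, and let $\bar\rho$ be the value of $\rho$ at its other end. Computing in two ways the index in the edge group of the subgroup generated by the two centres gives $m'=m\rho\bar\rho$. At our vertex, the $m$ over a given $e$ add up to $\nu$, and the $m'$ over a given $e'$ add up to $D'd'$. Hence the $m\bar\rho$ over a given $e'$ add up to $\nu a_v/a_{v'}$. It follows that
$$x^{e,e'}_{ij}=\sum m\rho^i\bar\rho^{\,j},\qquad y^{v,v'}_i=\sum\nu\rho^i$$
is a solution, where the sums run over the edges above $(e,e')$ and the vertices above $(v,v')$.\hfill$\square$

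\section{Proof of Theorems A and B}

The proof has four steps. In the first we reduce to prepared manifolds. In the second we show that common covers correspond to solutions of an infinite linear system. In the third we bound the hyperbolic pieces that can occur. In the fourth we reduce the scales of the Seifert pieces to finitely many, which gives the algorithm and the criterion.

We use the following known algorithms. One can compute the prime and JSJ decompositions and the Seifert invariants of the pieces \cite{JT}. One can compute hyperbolic structures, with algebraic holonomy, and decide whether two oriented hyperbolic manifolds are isometric by an orientation-preserving map \cite{manning,kuperberg}. In the cusped case one can list all the isometries, for instance from the Epstein--Penner decompositions \cite{EP,GHH,kuperberg}.

We also use one consequence of Margulis' theorem that the commensurator of a non-arithmetic lattice is discrete \cite{margulis}. Let $\mu_0>0$ be an explicit lower bound for the volumes of orientable hyperbolic 3-orbifolds \cite{meyerhoff}. If $\G,\G'$ are lattices in $\mathrm{Isom}^+(\HH^3)$ whose intersection has finite index in both, and $\G$ is non-arithmetic, then both lie in the commensurator of $\G$. Therefore
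\begin{equation}\label{marg}
[\G:\G\cap\G']\le \vol(\HH^3/\G')/\mu_0 .
\end{equation}

\subsection{\bf Step 1: Reduction to prepared manifolds.}
To deal with connected sums we must keep track of degrees. A \emph{common cover} of oriented manifolds $M,M'$ will mean an oriented compact manifold, possibly disconnected or empty, with orientation-preserving coverings onto $M$ and $M'$. Let $\Delta(M,M')\subset\Q_{\ge0}^2$ be the set of positive rational multiples of the pairs of degrees of common covers. It is a convex cone. If $M_1\to M$ is a cover of degree $n$, fibre products show that
\begin{equation}\label{rescale}
\Delta(M,M')=\{(nd,d'):(d,d')\in\Delta(M_1,M')\}.
\end{equation}

A \emph{linear description} of a cone $\Delta$ consists of a finite system $S(\eps)$ of homogeneous linear equations in non-negative unknowns, and two linear forms, all with coefficients in $\Q[\eps,\eps^{-1}]$. For rational $0<\eps<1$, let $\Delta_\eps$ be the set of pairs of values taken by the two forms on the rational solutions of $S(\eps)$. We require that $\Delta_\eps\subset\Delta$ for all such $\eps$, and that each point of $\Delta$ lies in $\Delta_\eps$ for all small enough $\eps$.

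Given linear descriptions of finitely many cones, one can decide whether they contain points satisfying given rational linear equations and inequalities. Indeed such points exist if and only if they exist in the cones $\Delta_\eps$ for all small $\eps$. To test this, run Fourier--Motzkin elimination \cite{schrijver} over the ordered field $\Q(\eps)$, with $\eps$ a positive infinitesimal. The computation tests the signs of finitely many rational functions, so it is valid for every small enough rational $\eps>0$.

\begin{prop}[The cone of degrees]\label{cone}
Let $M,M'$ be oriented irreducible 3-manifolds with infinite fundamental groups, with $M$ not totally arithmetic. One can compute a linear description of $\Delta(M,M')$.
\end{prop}

\noindent{\it Proof that Proposition \ref{cone} $\implies$ Theorem A.}
Replace $M$ and $M'$ by their orientation covers and orient them. It suffices to decide whether they have a non-empty common cover, and then to do the same for $M$ and $-M'$. Manifolds with finite group are covered by $S^3$ and form one class. Irreducibility is invariant under finite covers, and for irreducible manifolds with infinite groups we test whether $\Delta(M,M')\neq\{0\}$.

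So suppose that both are reducible. By residual finiteness, a search finds finite covers with torsion-free groups which contain non-separating spheres. We may therefore assume that
$$M=M_1\#\cdots\#M_k\,\#\,r(S^1\times S^2),\qquad r\ge1,$$
where the $M_i$ are irreducible with infinite groups, and similarly for $M'$. Put $\beta=k+r-1$ and $\beta'=k'+r'-1$.

A connected cover of $M$ of degree $n$ is the connected sum of the components of an $n$-fold cover of each $M_i$ and of $\tilde r$ copies of $S^1\times S^2$. If there are $\tilde k$ such components in all, counting spheres gives $\tilde k+\tilde r-1=n\beta$. Conversely, any choice of $n$-fold covers of the $M_i$, connected or not, occurs in a connected cover of $M$: let one of the $r$ free generators act on the sheets by an $n$-cycle.

We now use the uniqueness of oriented prime decompositions \cite{hempel76}. If $k=0$, a non-empty common cover exists exactly when $k'=0$ and $\beta,\beta'$ are both zero or both positive. The case $k'=0$ is symmetric. If $k,k'\ge1$, one exists exactly when there are points $(d_{ij},d'_{ij})\in\Delta(M_i,M'_j)$ with
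$$\sum_j d_{ij}=1/\beta\quad\text{for all }i,\qquad\sum_i d'_{ij}=1/\beta'\quad\text{for all }j.$$
This is decidable by Proposition \ref{cone}.

Finally let $M,M'$ be closed, and consider their groups. A closed orientable aspherical 3-manifold is determined by its group, up to a homeomorphism that may reverse orientation \cite{AFW}. So the same argument applies, with the uniqueness of free product decompositions in place of that of prime decompositions, and with $\Delta(M_i,M'_j)$ replaced by $\Delta(M_i,M'_j)+\Delta(M_i,-M'_j)$.\hfill$\square$

\begin{lem}[The geometric case]
Proposition \ref{cone} holds if $M$ or $M'$ is geometric.
\end{lem}

\begin{proof}
This case is known, and we only collect the facts \cite{scott,N97,MR}. The cone is $\{0\}$ unless both manifolds are Seifert, both $Sol$, or both hyperbolic. By \eqref{rescale} we may pass to finite covers.

Seifert manifolds are covered by oriented circle bundles over orientable surfaces. We take the Euler number to be 0 if there is a boundary. Two such bundles have a non-empty common cover exactly when both or neither are closed, their bases have Euler characteristics of the same sign, and their Euler numbers have the same sign.

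$Sol$ manifolds are covered by torus bundles with monodromy of trace greater than 2. Two of these have a non-empty common cover exactly when the eigenvalues generate the same real quadratic field. Orientation is no obstruction, because such a field has elements of negative norm.

If $M$ is non-arithmetic hyperbolic, \eqref{marg} leaves finitely many pairs of covers to compare. Arithmeticity can be read from the holonomy. Two arithmetic groups are commensurable up to conjugacy in $\mathrm{PSL}_2(\mathbb C)$ exactly when their invariant trace fields coincide and their invariant quaternion algebras are isomorphic \cite[Theorems 8.3.2 and 8.4.1]{MR}. This can be tested by computing ramification.

Suppose that the cone is not $\{0\}$. In the geometries $\HH^3$ and $\widetilde{SL}_2$ it is a ray, because volume is multiplicative, and a search for one common cover determines it. In the other cases some common cover covers itself with degree greater than 1, so the cone is the open quadrant together with $0$. This cone is described by the forms $x+\eps y$ and $\eps x+y$, with $x,y\ge0$.
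\end{proof}

In the remaining case a search finds prepared covers, and we apply \eqref{rescale}.

\stage{From now on $M$ and $M'$ are prepared.}

\subsection{\bf Step 2: Common covers as solutions of a linear system.}
Put $H_e=H_1(T_e;\Z)$ and $V_e=H_e\otimes\Q$, and identify $V_e$ with $V_{\bar e}$ by the gluing. Orient $T_e$ as a boundary component of the piece at the origin of $e$.

A \emph{label} is a triple $\ell=(e,e',L)$, where $L:V_e\to V_{e'}$ is an orientation-preserving linear isomorphism. We say that $\ell$ lies \emph{over} $e$ and over $e'$. Its \emph{reverse} is $\bar\ell=(\bar e,\bar e',L)$. We write $\det\ell$ for the determinant of $L$ in oriented bases of $H_e$ and $H_{e'}$. Thus $\det\ell=\det\bar\ell>0$.

A \emph{correspondence} from $v$ to $v'$ is a connected oriented manifold $N$ with orientation-preserving finite coverings $\vf:N\to M_v$ and $\vf':N\to M'_{v'}$, such that a boundary torus is sent to an inner torus by $\vf$ if and only if it is by $\vf'$. The two pieces are then both hyperbolic or both Seifert.

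A boundary torus $T$ of $N$ covering $T_e$ and $T_{e'}$ has the label $\ell=(e,e',\vf'_*\vf_*^{-1})$. One has $\deg(\vf'|_T)=\det\ell\cdot\deg(\vf|_T)$. Let $m_N(\ell)$ be the sum of $\deg(\vf|_T)$ over all the tori $T$ with label $\ell$. Passing to an $n$-fold cover of $N$ multiplies the function $m_N$ by $n$.

A \emph{weight} is a finitely supported function $m$ from labels to $\Q_{\ge0}$. It is \emph{symmetric} if $m(\bar\ell)=m(\ell)$ for all $\ell$. It is \emph{local} if it is a non-negative rational combination of functions $m_N$. Fix edges $e_0$ of $M$ and $e_0'$ of $M'$, and put
$$\delta(m)=\sum_{\ell\text{ over }e_0}m(\ell),\qquad\delta'(m)=\sum_{\ell\text{ over }e'_0}\det\ell\cdot m(\ell).$$

Given a common cover, isotope one of the two coverings so that the preimages of the two JSJ systems coincide. The pieces become correspondences. The sum of their functions $m_N$ is \emph{the weight of the cover}. It is symmetric and local, and the two degrees of the cover are the values of $\delta$ and $\delta'$ on it.

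For the converse we need covers with prescribed behaviour on the boundary.

\begin{lem}[Covers of surfaces]\label{surf}
Let $\Sigma$ be a compact oriented surface with non-empty boundary and $\chi(\Sigma)<0$. There is an integer $\kappa\geq1$ with the following property. Choose a list of positive degrees for each boundary circle, all the lists having the same sum $D$. Suppose that every degree, and the number of times it occurs in its list, is divisible by $\kappa$. Then $\Sigma$ has a connected $D$-fold cover with these boundary degrees.
\end{lem}

\begin{proof}
For a surface of positive genus, any such lists are realised by a connected cover, provided that the total number of boundary circles upstairs has the parity of $D\chi$ \cite[Lemma 3.2]{N01}.

Take a regular cover $\Sigma_1\to\Sigma$ of positive genus and of degree $\kappa_0$, and put $\kappa=2\kappa_0$. A boundary circle $c$ of $\Sigma$ has $\kappa_0/n_c$ preimages, each of the same degree $n_c$. If the degree $b$ is prescribed $n$ times over $c$, prescribe the degree $b/n_c$ exactly $nn_c/\kappa_0$ times over each preimage. The new lists all have sum $D/\kappa_0$. This sum and all the multiplicities are even, so the quoted result applies to $\Sigma_1$.
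\end{proof}

We use the following fact. \emph{There is $n_0$ such that, for every multiple $n$ of $n_0$, each piece $M_v$ has a finite cover $M_v^{(n)}$ in which every boundary torus over $T_e$, for $e\in\St(v)$, corresponds to the subgroup $nH_e$.} For Seifert pieces this follows from Lemma \ref{surf}. For hyperbolic pieces it is a consequence of Wise's work \cite{wise}; see \cite[Proposition 4.2]{DLW}.

\begin{lem}[Gluing]\label{glue}
$\Delta(M,M')$ is the set of pairs $(\delta(m),\delta'(m))$, where $m$ is a symmetric local weight.
\end{lem}

\begin{proof}
One inclusion was noted above. For the other, we may scale $m$ so that $m=\sum m_{N_i}$ for a finite family of correspondences $N_i$.

Choose a multiple $n$ of $n_0$ such that $nH_e\subset\vf_*H_1(T;\Z)$ for every inner torus $T$ of every $N_i$, where $T$ covers $T_e$. If $N_i$ covers $M_v$, let $\widetilde N_i$ be a component of the fibre product of $N_i$ and $M_v^{(n)}$ over $M_v$. Every inner torus of $\widetilde N_i$ then corresponds to the subgroup $nH_e$. Let $k_i$ be the degree of $\widetilde N_i$ over $N_i$, and let $k=\prod k_i$. Take $k/k_i$ copies of each $\widetilde N_i$. The total weight is $km$, so exactly $km(\ell)/n^2$ tori have label $\ell$. Since $m$ is symmetric, we can pair the tori labelled $\ell$ with those labelled $\bar\ell$.

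Two paired tori with labels $(e,e',L)$ and $(\bar e,\bar e',L)$ correspond to the same subgroup $nH_e$ of $H_e$, and to the same subgroup $L(nH_e)$ of $H_{e'}$. Hence there are homeomorphisms $h,h'$ between them which commute with the coverings of $T_e$ and of $T_{e'}$ respectively. These induce the same map on $H_1$, so they are isotopic. Gluing by the maps $h$ gives a cover of $M$, and gluing by the maps $h'$ gives a cover of $M'$. The two glued manifolds are homeomorphic as oriented manifolds, and the degrees are $k\delta(m)$ and $k\delta'(m)$.
\end{proof}

We now determine the weights that come from Seifert pieces. A \emph{state} is a triple $\alpha=(v,v',\rho)$, where $v,v'$ are Seifert vertices, both interior or both boundary, and $\rho\in\Q\smallsetminus\{0\}$. We call $\rho$ its \emph{scale}. A label $\ell=(e,e',L)$ \emph{belongs to} $\alpha$ if $e\in\St(v)$, $e'\in\St(v')$ and $Lf_v=\rho f_{v'}$. We then write
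$$Lc_e=s_\ell\,c_{e'}+t_\ell\,f_{v'},\qquad\text{so that}\quad\det\ell=s_\ell\,\rho>0 .$$
Consider the following equations, in which $\nu\ge0$ is an auxiliary unknown and the sums run over labels belonging to $\alpha$:
\begin{align}
\sum_{\ell\text{ over }e}m(\ell)&=\nu&&\text{for each }e\in\St(v),\tag{S1}\\
\sum_{\ell\text{ over }e'}|s_\ell|\,m(\ell)&=\frac{a_v}{a_{v'}}\,\nu&&\text{for each }e'\in\St(v'),\tag{S2}\\
\sum_\ell t_\ell\,m(\ell)&=0&&\text{if $v$ and $v'$ are interior.}\tag{S3}
\end{align}

\begin{lem}[Seifert correspondences]\label{seif}
If $N$ is a correspondence between Seifert pieces, all its labels belong to one state, and $m_N$ satisfies {\rm(S1)--(S3)}. Conversely, let $m$ be a non-zero weight supported on the labels of one state and satisfying {\rm(S1)--(S3)}. Then a positive multiple of $m$ is of the form $m_N$.
\end{lem}

\begin{proof}
Let $N$ be a correspondence from $v$ to $v'$. Each of the two coverings makes $N$ an oriented circle bundle. Let $D,D'$ be the degrees on the base and $d,d'$ the degrees on the fibre. Each of the two fibres generates the centre of $\pi_1(N)$, so they agree up to sign. Hence all the labels belong to one state, with $|\rho|=d'/d$. The quotient of $\pi_1(N)$ by its centre is free of rank $1+Da_v=1+D'a_{v'}$.

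Equation (S1) holds with $\nu=\deg\vf=Dd$. Over each $e'$ we have
$$\sum\det\ell\cdot m_N(\ell)=\deg\vf'=D'd'=|\rho|\,\nu\,a_v/a_{v'},$$
which is (S2). Now suppose that $v$ is interior. The boundary of the surface $\vf^{-1}(\Sigma_v\times\{1\})$ meets a torus $T$ over $T_e$ in the class $\deg(\vf|_T)\,\vf_*^{-1}(c_e)$. Applying $\vf'_*$ gives
$$\sum_\ell m_N(\ell)\,(s_\ell c_{e'}+t_\ell f_{v'})=0\quad\text{in}\quad H_1(M'_{v'};\Q)=H_1(\Sigma_{v'};\Q)\oplus\Q f_{v'}.$$
The coefficient of $f_{v'}$ gives (S3).

Conversely, let $m$ be given, and let $\sigma=\pm1$ be the sign of $\rho$. Choose positive integers $d,d'$ with $d'=|\rho|d$, and let $\kappa$ satisfy Lemma \ref{surf} for both $\Sigma_v$ and $\Sigma_{v'}$. For each $\ell$ in the support of $m$, choose $b_\ell>0$ such that $b_\ell$ and $b'_\ell=|s_\ell|b_\ell$ are multiples of $\kappa$ and $\tau_\ell=b_\ell t_\ell/d'$ is an integer. Then choose $K>0$ such that all the numbers $n_\ell=Km(\ell)/b_\ell$ are multiples of $\kappa$. Put $D=K\nu$ and $D'=K\nu a_v/a_{v'}$.

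For each $\ell=(e,e',L)$, prescribe $n_\ell$ circles of degree $b_\ell$ over $c_e$, and $n_\ell$ circles of degree $b'_\ell$ over $c_{e'}$. By (S1) and (S2), the degrees over each inner circle add up to $D$ and $D'$ respectively. If the surfaces have $u\ge1$ and $u'\geq1$ free circles, multiply $K$ so that $\kappa^2uu'$ divides $D$ and $D'$. Then prescribe $\kappa u'$ circles of equal degree over each free circle of $\Sigma_v$, and $\kappa u$ circles of equal degree over each free circle of $\Sigma_{v'}$.

Lemma \ref{surf} gives connected covers $F\to\Sigma_v$ and $F'\to\Sigma_{v'}$. They have the same number of boundary circles, and $\chi(F)=-Da_v=-D'a_{v'}=\chi(F')$. So there is a homeomorphism $h:F\to F'$ of degree $\sigma$ which sends the circles prescribed for $\ell$ to the circles prescribed for $\ell$, and free circles to free circles.

There is also a map $\theta:F\to S^1$ of degree $\tau_\ell$ on each circle prescribed for $\ell$. Indeed the only obstruction is the sum of the degrees on all the boundary circles. If there is a free circle, we choose the degree on it to make this sum vanish. Otherwise the sum is $\sum n_\ell\tau_\ell=(K/d')\sum t_\ell m(\ell)$, which vanishes by (S3).

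Let $N=F\times S^1$. Let $\vf$ be the product of $F\to\Sigma_v$ with $z\mapsto z^d$. Let $\vf'$ be the homeomorphism $(x,z)\mapsto(h(x),\theta(x)z^\sigma)$, followed by the product of $F'\to\Sigma_{v'}$ with $z\mapsto z^{d'}$. Both preserve orientation. On a torus prescribed for $\ell=(e,e',L)$, the map $\vf_*$ sends the boundary circle of $F$ and the fibre to $b_\ell c_e$ and $df_v$. The map $\vf'_*$ sends them to
$$\sigma b'_\ell c_{e'}+\tau_\ell d'f_{v'}=L(b_\ell c_e)\qquad\text{and}\qquad\sigma d'f_{v'}=L(df_v).$$
So this torus has label $\ell$, and $m_N(\ell)=n_\ell b_\ell d=Kd\,m(\ell)$.
\end{proof}

Call $\ell$ a \emph{Seifert label} if $\ell$ and $\bar\ell$ both belong to states. Let $\rho$ and $\bar\rho$ be their scales. Since $L$ is diagonal with respect to the two fibres, such a label is determined by $e,e',\rho,\bar\rho$. From $f_w=p_ec_e+q_ef_v$ we get
\begin{equation}\label{st}
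s_\ell=\bar\rho\,\frac{p_{e'}}{p_e},\qquad t_\ell=s_\ell\,\frac{q_{e'}}{p_{e'}}-\rho\,\frac{q_e}{p_e},\qquad\det\ell=\rho\bar\rho\,\frac{p_{e'}}{p_e}.
\end{equation}
For given $e,e'$ and given states at their two ends, the label exists exactly when $\rho\bar\rho\,p_ep_{e'}>0$.

Suppose that $v,v'$ are interior with only Seifert neighbours, and that the labels of $\alpha=(v,v',\rho)$ in the support of $m$ are Seifert labels. Substituting \eqref{st} shows that, in the presence of (S1) and (S2), equation (S3) is equivalent to
\begin{equation}\label{charge}
\nu\,\big(a_vk_{v'}-|\rho|\,a_{v'}k_v\big)=0 .
\end{equation}

\subsection{\bf Step 3: Bounding the hyperbolic pieces.}
Let $N$ be a correspondence between hyperbolic pieces with interiors $\HH^3/\G$ and $\HH^3/\G'$. By Mostow--Prasad rigidity there is $g\in\mathrm{Isom}^+(\HH^3)$ with $\vf'_*=g\vf_*g^{-1}$ on $\pi_1(N)$. The label at a parabolic point $\xi$ is induced by conjugation by $g$, from the stabiliser of $\xi$ to that of $g\xi$. It follows that $m_N$ is a multiple of $m_{N_g}$, where $N_g$ is the correspondence with interior $\HH^3/(\G\cap g^{-1}\G'g)$. We call $[\G:\G\cap g^{-1}\G'g]$ the \emph{index} of $N$.

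For a given bound $B$, one can compute a finite list of correspondences that includes every $N_g$ of index at most $B$. Enumerate the covers of $M_v$ of degree at most $B$, the covers of $M'_{v'}$ up to the corresponding bound on volume, and the orientation-preserving isometries between them. Keep those that match inner tori with inner tori.

\begin{lem}[One cusp controls the index]\label{cusp}
Let $v,v'$ be hyperbolic vertices, $e\in\St(v)$ and $C\ge1$. One can compute $B$ with the following property. If all the labels over $e$ of a correspondence from $v$ to $v'$ satisfy $C^{-1}\le\det\ell\le C$, then its index is at most $B$.
\end{lem}

\begin{proof}
Choose disjoint embedded neighbourhoods of all the cusps of both pieces, bounded by flat tori of one and the same area. Let $P$ be the set of horoballs of $\HH^3$ lying over the cusp $e$. Let $P'$ be the set of horoballs lying over all the cusps of $M'_{v'}$.

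Let $g$ come from a correspondence as in the statement. For $U\in P$, the horoball $gU$ is concentric with some $U'\in P'$. Let $\ell$ be the label at the centre of $U$. The quotients of $\partial U'$ and $g\partial U$ by their common stabiliser have areas in the ratio $\det\ell$. So these horospheres are at distance $\frac12|\log\det\ell|\le c$, where $c=\frac12\log C$.

Let $\mathcal G$ be the set of all $g\in\mathrm{Isom}^+(\HH^3)$ that send each member of $P$ to a horoball concentric with a member of $P'$, with boundaries at distance at most $c$. Then $\G'\mathcal G\,\G=\mathcal G$. The index of our correspondence is the number of cosets of $\G'$ in $\G'g\G$. It therefore suffices to bound the cardinality of $\G'\backslash\mathcal G$.

From the hyperbolic structures, compute a point $x$ and a number $R$ such that three distinct horoballs $U_1,U_2,U_3\in P$ come within distance $R$ of $x$. Compute also $x'$ and $R'$ such that the $\G'$-translates of the ball $B(x',R')$ cover the complement of the interiors of the members of $P'$.

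For $g\in\mathcal G$, the point $gx$ is within distance $R+c$ of three distinct members $U'_1,U'_2,U'_3$ of $P'$, concentric with the $gU_i$. One of them does not contain $gx$, so $gx$ is within distance $R+c$ of its boundary. After multiplying $g$ on the left by an element of $\G'$, we may thus assume that $gx\in B(x',R'+R+c)$. Then each $U'_i$ meets $B(x',R'')$, where $R''=R'+2R+2c$.

A horoball meeting $B(x',R'')$ contains a ball of radius 1 inside $B(x',R''+2)$. The members of $P'$ are disjoint, so at most $n=\vol B(x',R''+2)/\vol B(x',1)$ of them meet $B(x',R'')$. Finally, $g$ is determined by the images of the centres of $U_1,U_2,U_3$. Hence $\G'\backslash\mathcal G$ has at most $n^3$ elements.
\end{proof}

\begin{lem}[A Seifert piece controls the adjacent cusps]\label{anchor}
One can compute $C\geq1$ with the following property. In any common cover, the label of a torus between a Seifert piece and a hyperbolic piece satisfies $C^{-1}\le\det\ell\le C$.
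\end{lem}

\begin{proof}
Let $N$ be a Seifert piece of the cover, with state $(v,v',\rho)$, which has a hyperbolic neighbour. Let $E\subset\St(v)$ and $E'\subset\St(v')$ be the sets of edges ending at hyperbolic vertices. A label of $N$ lies over $E$ if and only if it lies over $E'$.

For $e\in E$, the adjacent cusp defines a Euclidean structure on $V_e\otimes\mathbb R$, which we normalise so that $H_e$ has covolume 1. Let $\lambda_e$ be the length of $f_v$ in this structure. Define $\lambda_{e'}$ for $e'\in E'$ in the same way.

If $\ell=(e,e',L)$ is a label of $N$ with $e\in E$, then $L$ is induced by an isometry on the hyperbolic side. So $L$ is a similarity, of ratio $\sqrt{\det\ell}$. Applying it to $f_v$ gives
$$\det\ell=\rho^2\lambda_{e'}^2/\lambda_e^2,\qquad\text{hence}\qquad|s_\ell|=|\rho|\,\lambda_{e'}^2/\lambda_e^2 .$$
Add the equations (S1) over $E$, add the equations (S2) over $E'$, and divide. With sums over the labels lying over $E$, this gives
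$$|\rho|\cdot\frac{\sum m_N(\ell)\,\lambda_{e'}^2/\lambda_e^2}{\sum m_N(\ell)}=\frac{|E'|\,a_v}{|E|\,a_{v'}} .$$
The fraction on the left is a weighted mean of finitely many computable positive numbers. We obtain computable positive upper and lower bounds for $|\rho|$, and hence for $\det\ell$.
\end{proof}

\begin{lem}[Algorithm for the hyperbolic pieces]\label{finite}
If $M$ is not totally arithmetic, one can compute a finite set $\N$ of hyperbolic correspondences with the following property. For every hyperbolic piece $N$ of every common cover, $m_N$ is a multiple of $m_{N_0}$ for some $N_0\in\N$.
\end{lem}

\begin{proof}
Say that a hyperbolic vertex $v$ of $M$ is \emph{bounded} once we have computed a bound for the index of all the pieces over $v$ in all common covers.

A non-arithmetic vertex is bounded by \eqref{marg}. A vertex adjacent to a Seifert vertex is bounded by Lemmas \ref{anchor} and \ref{cusp}. Now let $e$ join a hyperbolic vertex $v$ to a bounded vertex $w$. The labels of the pieces over $w$ lie in a finite computable set. Every label over $e$ in a common cover is the reverse of one of them. So Lemma \ref{cusp} bounds $v$.

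The graph of $M$ is connected and has a Seifert or a non-arithmetic vertex. Hence every hyperbolic vertex is eventually bounded. List the correspondences up to the bounds obtained.
\end{proof}

This is the only place where the hypothesis of Theorem A is used, and the lemma fails without it. If $M=M'$ is the double of a cusped arithmetic manifold, the double of any self-correspondence $N_g$ is a common cover, and the indices are unbounded.

\stage{Compute $\N$. Let $\LL_0$ be the finite set formed by the labels of the members of $\N$ and their reverses.}

\subsection{\bf Step 4: The commensurability algorithm.}
Call a state $(v,v',\rho)$ \emph{flexible} if $v$ and $v'$ have only Seifert neighbours, and either both are boundary vertices or $k_v=k_{v'}=0$. This condition does not involve $\rho$.

Let $\A_0$ be the finite set consisting of:
\begin{itemize}
\item[--] the states to which some label of $\LL_0$ belongs;
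\item[--] the states $(v,v',\rho)$ such that $v,v'$ are interior with only Seifert neighbours, $k_v\neq0$, and $|\rho|=a_vk_{v'}/(a_{v'}k_v)$.
\end{itemize}
No state of $\A_0$ is flexible. The state of any Seifert piece of a common cover is flexible or lies in $\A_0$. This follows from Lemma \ref{finite} if the piece has a hyperbolic neighbour, and from \eqref{charge} if it is interior and has none. In the remaining case it is flexible by definition.

For rational $0<\eps<1$, let $\A_\eps$ be the union of $\A_0$ and of the flexible states with $|\rho|\in\{\eps,\eps^{-1}\}$. Let $\LL_\eps$ be the union of $\LL_0$ and of the Seifert labels $\ell$ such that $\ell$ and $\bar\ell$ belong to states of $\A_\eps$.

The system $S(\eps)$ has the non-negative unknowns $m(\ell)$ for $\ell\in\LL_\eps$, $\nu_\alpha$ for $\alpha\in\A_\eps$, and $z_N$ for $N\in\N$. Its equations are:
\begin{itemize}
\item[--] $m(\bar\ell)=m(\ell)$ for all $\ell\in\LL_\eps$;
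\item[--] $m(\ell)=\sum_{N\in\N}z_N\,m_N(\ell)$ for each $\ell\in\LL_\eps$ that belongs to no state;
\item[--] (S1)--(S3) for each $\alpha\in\A_\eps$, with $\nu=\nu_\alpha$.
\end{itemize}
The unknowns and equations can be indexed independently of $\eps$. By \eqref{st}, the coefficients of the system and of $\delta,\delta'$ lie in $\Q[\eps,\eps^{-1}]$.

\begin{lem}[Two scales suffice]\label{two}
The system $S(\eps)$ and the forms $\delta,\delta'$ are a linear description of $\Delta(M,M')$.
\end{lem}

\begin{proof}
A rational solution of $S(\eps)$ is a symmetric weight, and it is local by Lemma \ref{seif}. So $\Delta_\eps\subset\Delta(M,M')$ by Lemma \ref{glue}.

Conversely, let $m$ be the weight of a common cover. By Lemma \ref{seif} it satisfies (S1)--(S3) at every state $\alpha$, for some $\nu_\alpha$. Write $\rho_\alpha$ for the scale of $\alpha$. Take any rational $\eps$ small enough that $\eps\le|\rho_\alpha|\le\eps^{-1}$ for every flexible state $\alpha$ occurring in the cover. We shall construct a solution $m^*$ of $S(\eps)$ with the same values of $\delta$ and $\delta'$.

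For each state $\alpha$ occurring in the cover we define a probability vector $P(\alpha,\cdot)$ on $\A_\eps$. If $\alpha\in\A_0$, put $P(\alpha,\alpha)=1$. If $\alpha$ is flexible, $P(\alpha,\cdot)$ is supported on the two states of $\A_\eps$ which have the same vertices as $\alpha$ and a scale of the same sign. It is determined by the condition
$$\sum_{\alpha^*}P(\alpha,\alpha^*)\,\rho_{\alpha^*}=\rho_\alpha .$$
Its entries are rational, and they are non-negative by the choice of $\eps$.

Write $m(e,e';\alpha,\gamma)$ for the value of $m$ on the Seifert label over $e,e'$ which belongs to $\alpha$ and whose reverse belongs to $\gamma$. Define
\begin{align*}
m^*(e,e';\alpha^*,\gamma^*)&=\sum_{\alpha,\gamma}P(\alpha,\alpha^*)\,P(\gamma,\gamma^*)\,m(e,e';\alpha,\gamma),\\
\nu^*_{\alpha^*}&=\sum_\alpha P(\alpha,\alpha^*)\,\nu_\alpha .
\end{align*}
On the labels that are not Seifert labels put $m^*=m$. Since $P$ preserves the signs of the scales, the first formula assigns weight only to labels that exist.

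The weight $m^*$ is symmetric and supported on $\LL_\eps$. By Lemma \ref{finite}, it satisfies the equations of the second kind for suitable $z_N$. It remains to check (S1)--(S3). If $\Phi$ is a function which is affine on each of the half-lines $(-\infty,0)$ and $(0,\infty)$, then
\begin{equation}\label{affine}
\sum_{\gamma^*}\Phi(\rho_{\gamma^*})\,m^*(e,e';\alpha^*,\gamma^*)=\sum_\alpha P(\alpha,\alpha^*)\sum_\gamma\Phi(\rho_\gamma)\,m(e,e';\alpha,\gamma).
\end{equation}
By \eqref{st}, for fixed $e,e',\rho$, the coefficients $1$, $|s_\ell|$ and $t_\ell$ are functions of $\bar\rho$ of this kind.

Suppose that $\alpha^*\in\A_0$. Only $\alpha=\alpha^*$ contributes to the right side of \eqref{affine}. So both sides of (S1)--(S3) at $\alpha^*$ are unchanged.

Suppose that $\alpha^*$ is flexible. Only Seifert labels are involved, and the coefficients $1$ and $|s_\ell|$ do not depend on $\rho$. By \eqref{affine}, equations (S1) and (S2) for $m^*$ at $\alpha^*$ are obtained by adding those for $m$ at the states $\alpha$, with coefficients $P(\alpha,\alpha^*)$. Equation (S3) is either absent or follows from \eqref{charge}, as both charges vanish.

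Finally, the coefficients $1$ and $\det\ell=\rho\bar\rho\,p_{e'}/p_e$ of $\delta$ and $\delta'$ are affine in each of $\rho,\bar\rho$ separately. Hence $\delta(m^*)=\delta(m)$ and $\delta'(m^*)=\delta'(m)$.
\end{proof}

This proves Proposition \ref{cone}, and with it Theorem A. For graph manifolds the parameter $\eps$ can be eliminated, as follows.

\begin{proof}[Proof of Theorem B]
To reverse the orientation of $M'$, reverse all the base surfaces. Then reverse both factors at the vertices of one colour of the bipartition. The result is again normalised, with the same $a_{v'}$ and $p_{e'}$ and with opposite charges. So it suffices to show that $\Delta(M,M')\neq\{0\}$ if and only if (B1)--(B4) have a solution with $\eta=1$.

Let $m$ be the weight of a non-empty common cover. All its labels are Seifert labels. Put
$$x^{e,e'}_{ij}=\sum_{\ell\text{ over }e,e'}|\rho|^i|\bar\rho|^j\,m(\ell),\qquad y_i^{v,v'}=\sum_{\alpha=(v,v',\rho)}|\rho|^i\,\nu_\alpha .$$
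Conditions (B1) and (B4) are immediate. Condition (B2) follows from (S1), (S2) and \eqref{st}, and (B3) follows from \eqref{charge} and the definition of a state.

Conversely, take a solution, and put $\mathbf u(\rho)=(1,\rho)^{\mathsf T}$. Consider a pair $(v,v')$ at which some $X^{e,e'}$ is non-zero. If $v,v'$ are interior and their charges are not both zero, (B3) and (B4) show that $\rho_0=a_vk_{v'}/(a_{v'}k_v)$ is defined and positive. They also show that the columns of each $X^{e,e'}$ at $(v,v')$ are multiples of $\mathbf u(\rho_0)$. In this case put $R(v,v')=\{\rho_0\}$. Otherwise the states at $(v,v')$ are flexible, and we put $R(v,v')=\{\eps,\eps^{-1}\}$.

In both cases the vectors $\mathbf u(\rho)$, for $\rho\in R(v,v')$, are linearly independent, and their span contains the columns of each $X^{e,e'}$ at $(v,v')$. By (B1) the same holds for the rows, with respect to the endpoints $(w,w')$ of $(e,e')$. So each non-zero matrix has a unique expansion
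$$X^{e,e'}=\sum_{\rho\in R(v,v')}\ \sum_{\bar\rho\in R(w,w')}m(e,e';\rho,\bar\rho)\;\mathbf u(\rho)\,\mathbf u(\bar\rho)^{\mathsf T}.$$
As $\eps\to0$, the basis $\mathbf u(\eps),\,\eps\,\mathbf u(\eps^{-1})$ tends to the standard basis. Hence each coefficient, multiplied by a suitable power of $\eps$, tends to an entry of $X^{e,e'}$. By (B4), all the coefficients are positive for small rational $\eps$. They define a non-zero weight $m$, which is symmetric by (B1).

By (B2) we can also write $y^{v,v'}=\sum_\rho\nu_\rho\,\mathbf u(\rho)$. Comparing the coefficients of $\mathbf u(\rho)$ in (B2) gives (S1) and (S2) at the state $(v,v',\rho)$. Equation (S3), when present, follows from \eqref{charge}. By Lemmas \ref{seif} and \ref{glue}, $M$ and $M'$ have a non-empty common cover.

It remains to test the conditions. The non-negative solutions of (B1)--(B3) form a cone, and linear programming finds a solution of maximal support in polynomial time \cite{schrijver}. If some matrix of this solution has both zero and non-zero entries, then that matrix vanishes in every solution satisfying (B4). Add the equations saying that it vanishes, and repeat. There are at most as many rounds as matrices. At the end, either all the matrices vanish and no solution exists, or we have a solution satisfying (B4).
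\end{proof}

\begin{thebibliography}{99}

\bibitem{AFW} M. Aschenbrenner, S. Friedl and H. Wilton, \emph{3-Manifold Groups}, European Mathematical Society, 2015.

\bibitem{AFWd} M. Aschenbrenner, S. Friedl and H. Wilton, \emph{Decision problems for 3-manifolds and their fundamental groups}, Geom. Topol. Monogr. 19 (2015), 201--236.

\bibitem{BN08} J. Behrstock and W. Neumann, \emph{Quasi-isometric classification of graph manifold groups}, Duke Math. J. 141 (2008), 217--240.

\bibitem{BN12} J. Behrstock and W. Neumann, \emph{Quasi-isometric classification of non-geometric 3-manifold groups}, J. Reine Angew. Math. 669 (2012), 101--120.

\bibitem{CKZ1} M. Casals-Ruiz, I. Kazachkov and A. Zakharov, \emph{On commensurability of right-angled Artin groups I: RAAGs defined by trees of diameter 4}, Rev. Mat. Iberoam. 35 (2019).

\bibitem{CKZ2} M. Casals-Ruiz, I. Kazachkov and A. Zakharov, \emph{On commensurability of right-angled Artin groups II: RAAGs defined by paths}, Math. Proc. Cambridge Philos. Soc. 170 (2021).

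\bibitem{DLW} P. Derbez, Y. Liu and S. Wang, \emph{Chern--Simons theory, surface separability, and volumes of 3-manifolds}, J. Topol. 8 (2015), 933--974.

\bibitem{epstein} D. Epstein, J. Cannon, D. Holt, S. Levy, M. Paterson and W. Thurston, \emph{Word Processing in Groups}, Jones and Bartlett, 1992.

\bibitem{EP} D. Epstein and R. Penner, \emph{Euclidean decompositions of noncompact hyperbolic manifolds}, J. Differential Geom. 27 (1988), 67--80.

\bibitem{GHH} O. Goodman, D. Heard and C. Hodgson, \emph{Commensurators of cusped hyperbolic manifolds}, Experiment. Math. 17 (2008), 283--306.

\bibitem{hempel76} J. Hempel, \emph{3-Manifolds}, Ann. of Math. Stud. 86, Princeton, 1976.

\bibitem{hempel87} J. Hempel, \emph{Residual finiteness for 3-manifolds}, Ann. of Math. Stud. 111, Princeton, 1987, 379--396.

\bibitem{JS} W. Jaco and P. Shalen, \emph{Seifert fibered spaces in 3-manifolds}, Mem. Amer. Math. Soc. 220 (1979).

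\bibitem{JT} W. Jaco and J. Tollefson, \emph{Algorithms for the complete decomposition of a closed 3-manifold}, Illinois J. Math. 39 (1995), 358--406.

\bibitem{kuperberg} G. Kuperberg, \emph{Algorithmic homeomorphism of 3-manifolds as a corollary of geometrization}, Pacific J. Math. 301 (2019), 189--241.

\bibitem{leighton} F. T. Leighton, \emph{Finite common coverings of graphs}, J. Combin. Theory Ser. B 33 (1982), 231--238.

\bibitem{MR} C. Maclachlan and A. Reid, \emph{The Arithmetic of Hyperbolic 3-Manifolds}, Springer, 2003.

\bibitem{manning} J. Manning, \emph{Algorithmic detection and description of hyperbolic structures on closed 3-manifolds with solvable word problem}, Geom. Topol. 6 (2002), 1--26.

\bibitem{margulis} G. Margulis, \emph{Discrete Subgroups of Semisimple Lie Groups}, Springer, 1991.

\bibitem{meyerhoff} R. Meyerhoff, \emph{A lower bound for the volume of hyperbolic 3-orbifolds}, Duke Math. J. 57 (1988), 185--203.

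\bibitem{N97} W. Neumann, \emph{Commensurability and virtual fibration for graph manifolds}, Topology 36 (1997), 355--378.

\bibitem{N01} W. Neumann, \emph{Immersed and virtually embedded $\pi_1$-injective surfaces in graph-manifolds}, Algebr. Geom. Topol. 1 (2001), 411--426.

\bibitem{P06} J.-P. Pr\'eaux, \emph{Conjugacy problem in groups of oriented geometrizable 3-manifolds}, Topology 45 (2006), 171--208.

\bibitem{P16} J.-P. Pr\'eaux, \emph{The conjugacy problem in groups of non-orientable 3-manifolds}, Groups Geom. Dyn. 10 (2016); arXiv:1202.4148.

\bibitem{schrijver} A. Schrijver, \emph{Theory of Linear and Integer Programming}, Wiley, 1986.

\bibitem{scott} P. Scott, \emph{The geometries of 3-manifolds}, Bull. London Math. Soc. 15 (1983), 401--487.

\bibitem{SS} P. Scott and H. Short, \emph{The homeomorphism problem for closed 3-manifolds}, Algebr. Geom. Topol. 14 (2014), 2431--2444.

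\bibitem{wise} D. Wise, \emph{The Structure of Groups with a Quasiconvex Hierarchy}, Ann. of Math. Stud. 209, Princeton, 2021.

\bibitem{woodhouse} D. Woodhouse, \emph{Revisiting Leighton's theorem with the Haar measure}, Math. Proc. Cambridge Philos. Soc. 170 (2021).

\end{thebibliography}

\end{document}
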